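# The Guderley imploding shock is nonlinearly unstable without radial symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guderley's converging shock was recently proved to be stable under radial perturbations. Approximate theories and computations have long predicted that it is unstable without symmetry. We prove this for the full compressible Euler equations, in dimensions 2 and 3, for every adiabatic exponent $1<\gamma\le 5/3$. The linearized problem has an unstable dipole eigenvalue that does not come from a symmetry. Each higher harmonic is also unstable when $\gamma$ is close enough to 1. Every unstable non-radial mode is tangent to an exact, piecewise analytic shock solution. The proofs use no computer assistance.

## 1. Introduction

### 1.1 Previous results

Guderley's solution [11] describes a self-similar shock converging into a cold ideal gas at rest. Jang, Liu and Schrecker [12] constructed it rigorously. Cialdea, Shkoller and Vicol [8] showed that it arises from shock-free data. Cialdea [7] gave a computer-assisted proof that it is nonlinearly stable under *radial* perturbations, for $d=3$ and $1<\gamma\le5/3$.

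Instability without symmetry is predicted by Whitham's approximate shock dynamics [16, 10]. It is also seen in the numerical mode analyses of Brushlinskii and Kazhdan [4], Brushlinskii [3], Wu and Roberts [17], and Murakami, Sanz and Iwamoto [15]. Cialdea describes the expected picture as radial stability and non-radial instability, and proves the first half. We prove the second half. To our knowledge it had not been proved even at the linear level.

Cicortas, Rodnianski and Sandine [9] recently proved instability of shock-free isentropic implosions under radial perturbations. Those are different solutions, with a different mechanism. See [6] for a survey of implosions.

### 1.2 Setting

Fix $d\in\{2,3\}$ and $1<\gamma\le5/3$, and let $\lambda>1$ be the Guderley exponent. Put
$$m=d-1,\qquad \varepsilon=\lambda-1,\qquad k=2\varepsilon/\gamma,\qquad t=-e^{-\lambda\tau}/\lambda,\qquad x=\log r+\tau .$$
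The Guderley shock is $r=e^{-\tau}$, that is, $x=0$.

Let $\theta$ be the angle from a fixed axis. We consider flows with a shock at $x=\eta(\tau,\theta)$. Inside the shock, $(\rho,u,p)=(1,0,0)$. Outside it, write
$$u=r^{-\varepsilon}(\mathsf u\,e_r+\mathsf w\,e_\theta),\qquad p=\gamma^{-1}r^{-2\varepsilon}e^{\gamma\Pi},\qquad \rho=e^{\Pi-S},\qquad \mathsf c^2=e^{(\gamma-1)\Pi+S}.$$
All functions are $2\pi$-periodic in $\theta$, with $\mathsf w$ odd and the others even. Set $\mathsf D=\mathsf u\partial_x+\mathsf w\partial_\theta$ and $\operatorname{div}\mathsf w=\partial_\theta\mathsf w+(m-1)\cot\theta\,\mathsf w$. For $\Psi=(\mathsf u,\Pi,S,\mathsf w)$, the Euler equations of an ideal gas are
$$(\partial_\tau+\partial_x)\Psi+e^{-\lambda x}\begin{pmatrix}\mathsf D\mathsf u-\varepsilon\mathsf u^2-\mathsf w^2+\mathsf c^2(\partial_x\Pi-k)\\ \mathsf D\Pi+\partial_x\mathsf u+(m-\varepsilon-k)\mathsf u+\operatorname{div}\mathsf w\\ \mathsf DS-k\mathsf u\\ \mathsf D\mathsf w+(1-\varepsilon)\mathsf u\mathsf w+\mathsf c^2\partial_\theta\Pi\end{pmatrix}=0. \tag{1.1}$$
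Guderley's solution is a stationary solution $\bar\Psi(x)$ with $\eta=0$ and $\mathsf w=0$.

The inward normal speed of the shock is $r^{-\varepsilon}D$, where
$$D=e^{\lambda\eta}(1-\eta_\tau)(1+\eta_\theta^2)^{-1/2}.$$
The Rankine–Hugoniot conditions at $x=\eta$ are
$$(\mathsf u,\mathsf w)=-\frac{2D}{\gamma+1}\frac{(1,-\eta_\theta)}{\sqrt{1+\eta_\theta^2}},\qquad \Pi-\bar\Pi(0)=S-\bar S(0)=\frac2\gamma\log D. \tag{1.2}$$

An *analytic shock solution* is a solution of (1.1)–(1.2) with $D>0$, with $\eta$ real-analytic, and with $\Psi$ real-analytic on $\{x\ge\eta\}$. It is an entropy weak solution of the Euler equations on all of $\mathbb R^d$. It is determined within this class by its initial data, because (1.1)–(1.2) determine all its time derivatives. We measure its distance from Guderley's solution by
$$\operatorname{dist}_j(\tau)=\|\eta(\tau)\|_{C^j}+\|\Psi(\tau,\eta+x,\theta)-\bar\Psi(x)\|_{C^j(\{x\ge0\})}.$$
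This controls the relative size of the perturbation uniformly out to $r=\infty$.

### 1.3 Results

**Theorem 1 (nonlinear instability).** *Let $d\in\{2,3\}$ and $1<\gamma\le5/3$. There are $\mu\in(0,1)$, $c_0>0$ and constants $K_j$ with the following property. For every $\tau_1>0$ there is an analytic shock solution on $0\le\tau\le\tau_1$ with*
$$\operatorname{dist}_j(0)\le K_je^{-\mu\tau_1}\qquad\text{for all }j,$$
*whose pressure immediately behind the shock satisfies*
$$\max_\theta p\ge(1+c_0)\min_\theta p\qquad\text{at }\tau=\tau_1 .$$

Thus a perturbation of size $O(r_1^{\mu})$ breaks the symmetry by a fixed amount when the shock has shrunk to radius about $r_1=e^{-\tau_1}$. The pressure ratio is invariant under translations, rotations, scalings and Galilean boosts. It equals 1 for a flow that is radial about any centre. So no modulation of symmetry parameters removes the instability.

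Let $Y_\ell=\cos\ell\theta$ if $d=2$ and $Y_\ell=P_\ell(\cos\theta)$ if $d=3$. A number $\mu$ is an *eigenvalue of degree $\ell$* if the linearization of (1.1)–(1.2) at $\bar\Psi$ has a solution proportional to $e^{\mu\tau}$, analytic on $x\ge0$, with $\eta=e^{\mu\tau}Y_\ell$. Scaling, time translation and space translation give $(\mu,\ell)=(0,0)$, $(\lambda,0)$ and $(1,1)$.

**Theorem 2 (unstable spectrum).** *Let $d\in\{2,3\}$.*

*(a) For every $1<\gamma\le5/3$ there is an eigenvalue of degree 1 in $(0,1)$.*

*(b) For every $\ell\ge2$ there is $\gamma_\ell>1$ such that, for $1<\gamma<\gamma_\ell$, there are eigenvalues of degree $\ell$ in both $(0,\frac12)$ and $(\frac12,1)$. In particular, the number of unstable modes tends to infinity as $\gamma\downarrow1$.*

**Theorem 3 (exact unstable solutions).** *Let $d\in\{2,3\}$ and $1<\gamma\le5/3$. Let $\mu\in\mathbb C$ be an eigenvalue of degree $\ell\ge1$ with $\operatorname{Re}\mu>0$. Then there is an analytic shock solution on some interval $(-\infty,\tau_*]$ such that, for every $j$,*
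$$\operatorname{dist}_j(\tau)=O(e^{\tau\operatorname{Re}\mu}),\qquad \eta=\operatorname{Re}(e^{\mu\tau})Y_\ell+O(e^{\frac32\tau\operatorname{Re}\mu}).$$
*The expansion of $\eta$ may be differentiated any number of times.*

We do not prove that the oscillatory modes with $\ell\ge2$, seen numerically at $\gamma=7/5$ and $5/3$, exist. Nor do we describe the flow after it leaves a neighbourhood of Guderley's solution.

Theorem 2 rests on a positivity structure of the mode equations between the shock and the sonic point, which determines the sign of an Evans function. Theorem 3 cannot be taken from Majda's theory [14], since the uniform Lopatinskii condition fails for a shock entering a cold gas (see (5.5)). We instead sum a series in the unstable exponentials. All its frequencies lie in a cone that avoids the degeneracy.

Throughout, $K$ and $c$ denote positive constants that may change from line to line.

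## 2. The profile

Write $\bar{\mathsf u}=e^{\lambda x}V$, $\bar{\mathsf c}=e^{\lambda x}C$, and
$$W=1+V,\qquad \Delta=C^2-W^2,\qquad g=\bar\Pi'-k .$$
The stationary equations are $\bar S'=kV/W$ and
$$V'+Wg=-dV-k,\qquad WV'+C^2g=-V(\lambda+V),\qquad \frac{2C'}C=(\gamma-1)g-\frac kW-2. \tag{2.1}$$
Eliminating $V'$ gives
$$\Delta g=N(W):=mW^2+(k-\varepsilon-m)W+\varepsilon=m(W-W_6)(W-W_8),\qquad W_6\le W_8. \tag{2.2}$$
The labels 6 and 8 follow [12]. The values at $x=0$ are
$$V_1=-\frac2{\gamma+1},\qquad W_1=\frac{\gamma-1}{\gamma+1},\qquad C_1^2=\frac{2\gamma}{\gamma+1}W_1,\qquad \Delta(0)=W_1 .$$

We use the following facts from [12, Theorem 2.9 and Remark 2.10], valid for $d=2,3$ and $1<\gamma\le5/3$.

* **(G1)** $V$ and $C$ are analytic on $[0,\infty)$. The function $V$ increases from $V_1$ to $0$, and $C>0$ decreases from $C_1$ to $0$.
* **(G2)** At the sonic point $x_s>0$, where $W=C$, one has $W=W_6$.
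* **(G3)** With $V_6=W_6-1$,
$$0<\varepsilon\le \frac{m\gamma}{(\sqrt\gamma+\sqrt2)^2},\qquad 2\lambda+(2+d(\gamma-1))V_6>0 .$$

In the notation of [12], (G3) is $z_g<z\le z_M$. The second inequality says $V_6>V_4$, which is equivalent to $z>z_g$.

Since $W_6W_8=\varepsilon/m<1/4$, on $[0,x_s]$ we have
$$W_1\le W\le W_6\le C\le C_1,\qquad W<\tfrac12<|V|,\qquad \varepsilon<\tfrac12 .$$
Also $k\le 2m(\sqrt\gamma+\sqrt2)^{-2}$, so $k<0.4m$ and $(\gamma-1)k<0.2m$. Finally, $N(1)=k$ gives $m(1-W_8)=k/|V_6|>0$.

**Lemma 2.1.** *On $[0,x_s]$:*

1. $0\le2Wg\le m(W_8-W)\le-N'(W)$, *and* $(\gamma-1)Wg<\frac12$.
2. $V'\ge(1+0.3m)|V|\ge0.8m|V|$.
3. $V^2>2C^2/\gamma$. *Moreover* $g(x_s)>0$.
4. $M:=-2CC'-(\gamma-1)WV'>0$.

*Proof.* (1) For $x<x_s$,
$$2Wg=\frac{2W}{C+W}\cdot\frac{W_6-W}{C-W}\cdot m(W_8-W),$$
and both fractions lie in $[0,1]$. Also $-N'(W)=m(W_6+W_8-2W)$. The bounds extend to $x_s$ by continuity. Since $m\le2$ and $W_8<1$, we get $(\gamma-1)Wg<(\gamma-1)(1-W_1)\le\frac12$.

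(2) By (1), $Wg\le\frac m2|V|-\frac k{2|V_6|}$. Since $1-\frac1{2|V_6|}\le\frac{|V_6|}2\le\frac{|V|}2$,
$$V'=d|V|-k-Wg\ge\Big(1+\frac{m-k}2\Big)|V| .$$

(3) Use (2.1) and $N=-mW|V|+kW+\varepsilon|V|$ to get
$$\Big(\log\frac{C^2}{V^2}\Big)'=\frac{(\gamma-1)k}W-\frac{2N}{W|V|}+g\Big(\gamma-1-\frac{2W}{|V|}\Big).$$
The last two terms are nonpositive, because $2W/|V|\ge2W_1/|V_1|=\gamma-1$. The first is at most $W'/(2W)$, because $W'\ge0.4m$. Hence
$$\frac{2C^2}{\gamma V^2}\le(\gamma-1)\sqrt{W/W_1}\le\sqrt{(\gamma^2-1)/2}<1 .$$
If $W_6=W_8$, then $W_6^2=\varepsilon/m$ and $V_6^2=k/m$, which contradicts this bound at $x_s$. So $N'(W_6)<0$. Put $\kappa=(V'-C')(x_s)>0$. L'Hôpital's rule in (2.2) gives
$$2\kappa Wg=-N'(W)V'>0\qquad\text{at }x_s. \tag{2.3}$$

(4) By (2.1),
$$M=C^2(2+k/W)-(\gamma-1)(1-W)(\varepsilon+W).$$
Replace $C$ by $W_6$ to obtain a lower bound $M_0(W)$. For $W\le W_6<\frac12$ we have $M_0'(W)\le-k+(\gamma-1)\varepsilon\le0$. Using $N(W_6)=0$ and (G3),
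$$M\ge M_0(W_6)=W_6\big[2\lambda+(2+d(\gamma-1))V_6\big]>0.\qquad\square$$

## 3. The Evans function

### 3.1 The mode equations

Let $L=\ell(\ell+d-2)$, so that $\operatorname{div}\partial_\theta Y_\ell=-LY_\ell$. Degree 1 corresponds to $L=m$. Linearize (1.1) in the direction
$$e^{\mu\tau}\big(e^{\lambda x}vY_\ell,\ -qY_\ell,\ sY_\ell,\ e^{\lambda x}h\,\partial_\theta Y_\ell\big).$$
For $\Phi=(v,q,s,h)$ this gives $\mathcal L_\mu\Phi=0$, where
$$\mathcal L_\mu\Phi=\mu\Phi+\begin{pmatrix}Wv'-C^2q'+(\lambda+2V+V')v+C^2g\,(s-(\gamma-1)q)\\ Wq'-v'-(g+d)v+Lh\\ Ws'-kv/W\\ Wh'+(\lambda+2V)h-C^2q\end{pmatrix}.$$
Linearize (1.2) with $\eta=e^{\mu\tau}Y_\ell$, including the term $\eta\bar\Psi'(0)$ due to the displaced shock. This gives $\Phi(0)=\mathcal S_\mu(0)$, where
$$\mathcal S_\mu(x)=\Big(-\mu V-V',\ \ g-\frac{2\delta}\gamma,\ \ \frac kW+\frac{2\delta}\gamma,\ \ -V\Big),\qquad \delta=1-\mu .$$

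The equation $\mathcal L_\mu\Phi=f$ is equivalent to $\Phi'=\mathbf B\Phi+\hat f$, with
$$\hat f=\Big(-\frac{Wf_1+C^2f_2}\Delta,\ -\frac{f_1+Wf_2}\Delta,\ \frac{f_3}W,\ \frac{f_4}W\Big), \tag{3.1}$$
and where $\Phi'=\mathbf B\Phi$ is the system
$$\begin{aligned}\Delta v'&=\big(W(\mu+\omega)-\Delta(g+d)\big)v+C^2\big(\mu-(\gamma-1)Wg\big)q+WC^2g\,s+C^2Lh,\\ \Delta q'&=(\mu+\omega)v+\big(\mu W-(\gamma-1)C^2g\big)q+C^2g\,s+WLh,\\ Ws'&=kv/W-\mu s,\\ Wh'&=C^2q-(\mu+\lambda+2V)h .\end{aligned} \tag{3.2}$$
Here
$$\omega=\lambda+2V+V'-W(g+d)=-N'(W)-2Wg ,$$
which is nonnegative on $[0,x_s]$ by Lemma 2.1(1).

### 3.2 The sonic point

Put $\xi=x_s-x$, so that $\Delta=2W_6\kappa\xi+O(\xi^2)$. Then $\mathbf B=\mathbf e\mathbf r/\xi+{}$(holomorphic), where, with all coefficients evaluated at $x_s$,
$$\mathbf e=(W,1,0,0)^{\mathsf T},\qquad \mathbf r=\frac1{2W\kappa}\big(\mu+\omega,\ W(\mu-(\gamma-1)Wg),\ W^2g,\ WL\big).$$
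By (2.3),
$$\alpha:=\mathbf r\mathbf e=\frac{2\mu+\omega-(\gamma-1)Wg}{2\kappa}=\frac\mu\kappa+\frac{gM}{2\kappa V'} .$$
Lemma 2.1 shows that $\operatorname{Re}\alpha>0$ on a neighbourhood of $\{\operatorname{Re}\mu\ge0\}$. There, Frobenius theory gives the following.

* The matrices $j+\mathbf e\mathbf r$, $j\ge1$, are invertible. So the solutions of (3.2) holomorphic at $x_s$ form a three-dimensional space, parametrized by $\Phi(x_s)\in\ker\mathbf r$.
* A fourth solution has the form $\xi^{-\alpha}(\mathbf e+o(1))$ as $\xi\downarrow0$.
* The matrices $\alpha+j-\mathbf e\mathbf r$, $j\ge1$, are invertible. So the adjoint system $\psi'=-\psi\mathbf B$ has a row solution $\psi=\xi^\alpha(\mathbf r+O(\xi))$ on $[0,x_s)$, holomorphic in $\mu$.

For a solution $\Phi$ of (3.2), the product $\psi\Phi$ is constant. It is $0$ for the holomorphic solutions and $\alpha$ for the fourth one. Define the Evans function
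$$E(\mu,L)=\psi(0)\,\mathcal S_\mu(0).$$
It is holomorphic in $\mu$ and real for real $\mu$. The solution $\Phi^{\rm sh}$ of (3.2) with $\Phi^{\rm sh}(0)=\mathcal S_\mu(0)$ satisfies
$$\xi^\alpha\Phi^{\rm sh}\to(E/\alpha)\,\mathbf e\qquad\text{as }\xi\downarrow0, \tag{3.3}$$
and it is holomorphic at $x_s$ exactly when $E=0$. There is no other singular point on $[0,\infty)$. Hence **the eigenvalues with $\operatorname{Re}\mu\ge0$ are the zeros of $E(\cdot,L)$.**

### 3.3 Comparison functions

Let $a\ge0$ be a constant and $\chi$ a smooth function on $[0,x_s]$. Put
$$\Phi^{a,\chi}=e^{-ax}\big(\mathcal S_\mu+(0,0,0,\chi)\big),\qquad \Theta=\mu(\lambda-\mu)-a(\varepsilon+\delta W).$$

**Lemma 3.1.** *We have $\mathcal L_\mu\Phi^{a,\chi}=-e^{-ax}f$, where*
$$\begin{aligned}f_1&=\Theta|V|+2a\delta C^2/\gamma,\\ f_2&=2\Theta/\gamma+\big(a(m+\delta)-L\big)|V|-L\chi,\\ f_3&=-2\Theta/\gamma,\\ f_4&=\big(\delta+(a-1)W\big)|V|-2\delta C^2/\gamma-W\chi'-\big(\varepsilon-\delta+(2-a)W\big)\chi .\end{aligned} \tag{3.4}$$
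*Moreover,*
$$E(\mu,L)=-\psi_4(0)\chi(0)+\int_0^{x_s}e^{-ax}\,\psi\hat f\,dx. \tag{3.5}$$

*Proof.* Consider the first three rows of $\mathcal L_\mu\mathcal S_\mu$. Apart from $-LV$ in the second row, the terms independent of $\mu$ cancel. This follows by differentiating the first two equations of (2.1) and using the third. The remaining terms are $\mu$ times
$$-(\mu+\lambda+2V)V-2(WV'+C^2g),\qquad V'+Wg+dV-\frac{2\delta}\gamma,\qquad k+\frac{2\delta}\gamma .$$
Apply (2.1) to these and to the fourth row. With $b=\mu(\lambda-\mu)$,
$$\mathcal L_\mu\mathcal S_\mu=\Big(bV,\ -\frac{2b}\gamma-LV,\ \frac{2b}\gamma,\ (\delta-W)V+\frac{2\delta C^2}\gamma\Big).$$
The coefficient of $\Phi'$ in $\mathcal L_\mu$ is the matrix $\mathcal A\Phi=(Wv-C^2q,\,Wq-v,\,Ws,\,Wh)$. With $b_1=\varepsilon+\delta W$, (2.1) gives
$$\mathcal A\mathcal S_\mu=\Big(b_1V+\frac{2\delta C^2}\gamma,\ -(m+\delta)V-\frac{2b_1}\gamma,\ \frac{2b_1}\gamma,\ -WV\Big).$$
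Now (3.4) follows from $\mathcal L_\mu e^{-ax}=e^{-ax}(\mathcal L_\mu-a\mathcal A)$.

For (3.5), integrate $(\psi\Phi^{a,\chi})'=-e^{-ax}\psi\hat f$. The integrand is $O(\xi^{\operatorname{Re}\alpha-1})$, and there is no boundary term at $x_s$. $\square$

For orientation, the approximate theory [10, 16] predicts $\mu(\lambda-\mu)=L\varepsilon/m$ in our notation. For $\ell=1$ its roots are $1$ and $\varepsilon$. We do not use this prediction.

## 4. Proof of Theorem 2

A linear ODE system is *cooperative* if its off-diagonal coefficients are nonnegative. With nonnegative sources, such a system preserves componentwise nonnegativity and componentwise positivity.

**Proposition 4.1.** *$E(0,L)>0$ for every $L>0$.*

*Proof.* Take $\mu=a=0$ and $\chi=0$ in Lemma 3.1. Then $f=(0,-L|V|,0,V^2-2C^2/\gamma)$. Write $\Phi^{\rm sh}-\mathcal S_0=(v,q,s,h)$ and $\vartheta=s-(\gamma-1)q$. These functions vanish at $x=0$ and satisfy
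$$\begin{aligned}\Delta v'&=\big(W\omega-\Delta(g+d)\big)v+WC^2g\,\vartheta+C^2L(h+|V|),\\ \Delta q'&=\omega v+C^2g\,\vartheta+WL(h+|V|),\\ s'&=kv/W^2,\\ Wh'&=C^2q-(\lambda+2V)h+V^2-2C^2/\gamma .\end{aligned}$$
So $(v,\vartheta)$ solves a $2\times2$ system with source
$$\frac{L(h+|V|)}{\Delta}\big(C^2,\,-(\gamma-1)W\big)$$
and trace
$$\mathsf t=\frac{W\omega-(\gamma-1)C^2g}\Delta-(g+d)=\frac\alpha\xi+O(1).$$
By Lemma 3.1 with $L=0$, the homogeneous $2\times2$ system is solved by the corresponding components of $\mathcal S_0$. By (2.1) these are $(-V',-2C'/C)$. The Wronskian $Z=-2C'v/C+V'\vartheta$ therefore satisfies
$$Z'=\mathsf tZ+\frac{ML(h+|V|)}\Delta. \tag{4.1}$$

Substitute $\vartheta=(Z+2C'v/C)/V'$ in the equation for $v$, and $\vartheta=s-(\gamma-1)q$ in the equation for $q$. By Lemma 2.1, the five functions $(v,q,s,h,Z)$ then solve a cooperative system on $[0,x_s)$, with nonnegative sources and zero data. Hence they are all nonnegative.

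The source in (4.1) is now strictly positive, so $Z\ge c\,\xi^{-\alpha}$ near $x_s$. Thus $\Phi^{\rm sh}$ is unbounded, and $E\ne0$. Since $v\ge0$, (3.3) gives $E>0$. $\square$

**Proposition 4.2.** *Let $L>0$.*

*(i) $E(1,L)$ has the sign of $L-m$.*

*(ii) Let $\frac12\le\mu<1$. Suppose that $a\ge0$ and $\chi$, with $\chi(0)\ge0$, can be chosen so that on $[0,x_s]$*
$$\Theta>0,\qquad f_4\le0,\qquad f_2+Wf_1/C^2\ge0. \tag{4.2}$$
*Then $E(\mu,L)<0$.*

*Proof.* For $\mu\ge\frac12$, Lemma 2.1 shows that (3.2) is cooperative on $[0,x_s)$ and that every entry of $\mathbf r$ is positive. Thus $\psi>0$ near $x_s$. Since $d\psi/d\xi=\psi\mathbf B$ is cooperative, $\psi>0$ on all of $[0,x_s)$.

For (i), take $\mu=a=1$ and $\chi=0$. Then $\hat f=(L-m)|V|\,\Delta^{-1}(C^2,W,0,0)$, and (3.5) applies.

For (ii), note that $f_1>0$, so $f_1+Wf_2\ge(1-W^2/C^2)f_1\ge0$. By (3.1), $\hat f\le0$ componentwise and $\hat f_3<0$. Apply (3.5). $\square$

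In the rest of this section, $\nu=W/W_1\ge1$. Since $W\le C\le C_1$ on $[0,x_s]$,
$$\frac W{C^2}\ge\frac{\gamma+1}{2\gamma}\,\nu,\qquad \nu^2\le\frac2{1-1/\gamma}. \tag{4.3}$$

**Proof of Theorem 2(a).** Take $L=m$, $a=1$ and $\chi=\delta\int_0^x|V|/W$. For small $\delta>0$,
$$\Theta=\delta(|V|-\varepsilon-\delta)>0,\qquad f_4=-2\delta C^2/\gamma-(\varepsilon-\delta+W)\chi<0 .$$
Lemma 2.1(2) gives $m\chi\le\frac54\delta\log\nu$. Hence, uniformly on $[0,x_s]$,
$$\frac{f_2+Wf_1/C^2}\delta\ge I-\frac54\log\nu-K\delta,\qquad I:=\frac2\gamma-k+|V|+\frac W{C^2}|V|(|V|-\varepsilon).$$
We check that $I>\frac54\log\nu$.

*Case $\frac54\le\gamma\le\frac53$.* By (G3), $k\le4/(\frac{13}4+\sqrt{10})<\frac58$, so $I>\frac2\gamma-\frac18$. By (4.3), it suffices to show
$$\frac58\log\frac2{1-y}\le2y-\frac18\qquad\text{for }y=\frac1\gamma\in\Big[\frac35,\frac45\Big].$$
The left side is convex. At the endpoints, $\frac58\log5<1.01<1.075$ and $\frac58\log10<1.44<1.475$.

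*Case $1<\gamma\le\frac54$.* Here $W\le C_1<0.36$, and $\varepsilon<0.39$ by (G3). Thus $\frac2\gamma-k=\frac2\gamma(1-\varepsilon)>0.96$, and (4.3) gives
$$I>0.96+0.64+0.9\cdot0.64\cdot0.25\,\nu=1.6+0.144\,\nu .$$
The tangent line at $\nu=9$ gives $\frac54\log\nu\le\frac54(\log9-1)+\frac5{36}\nu<1.5+0.14\,\nu$.

So (4.2) holds for small $\delta$, and $E(\mu,m)<0$ for $\mu$ slightly less than 1. Since $E(0,m)>0$, there is a zero in $(0,1)$. $\square$

**Proof of Theorem 2(b).** Fix $L>m$. Take $\mu=\delta=\frac12$ and
$$\chi=3\nu^{3/4},\qquad a=L+2\sup_{y\ge0}\big(3Ly^{3/4}-y/5\big).$$
The number $a$ does not depend on $\gamma$. As $\gamma\downarrow1$ we have $W\le C\le C_1\to0$ on $[0,x_s]$, and $\varepsilon=mW_6W_8\to0$. So $\Theta\to\frac14$ and $|V|\to1$ uniformly, and $V'\ge1$ by Lemma 2.1(2).

Since $W\chi'=\frac34V'\chi$ and $\chi\ge3$,
$$f_4\le\tfrac12+o(1)-\big(\tfrac14-o(1)\big)\chi<0 .$$
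By (4.3), for $\gamma$ close to 1,
$$f_2+Wf_1/C^2\ge\tfrac12(a-L)-3L\nu^{3/4}+\nu/5\ge0 .$$
Thus $E(\frac12,L)<0$, while $E(0,L)>0$ and $E(1,L)>0$. $\square$

**Remark (generic linear growth).** Let $\mu>0$ be an eigenvalue of degree $\ell$. Let $(\Phi(\tau,x),\eta(\tau))$ be the $Y_\ell$-component of any $C^1$ solution of the linearized problem. Then $\mathcal L_\mu\Phi=(\mu-\partial_\tau)\Phi$ and $\Phi(\tau,0)=\eta\mathcal S_\mu(0)+(\eta_\tau-\mu\eta)\partial_\mu\mathcal S_\mu(0)$. Pairing with $\psi$ shows that
$$\mathcal Q=\int_0^{x_s}\psi\hat\Phi\,dx-\eta\,\psi(0)\,\partial_\mu\mathcal S_\mu(0)$$
satisfies $\mathcal Q(\tau)=e^{\mu\tau}\mathcal Q(0)$. So every such solution with data outside the hyperplane $\mathcal Q=0$ grows at least like $e^{\mu\tau}$ in the supremum norm.

## 5. The inhomogeneous linear problem

Near $(V,C)=(0,0)$, the profile equations read $(V,C)'=-\lambda(V,C)+O(V^2+C^2)$. By Poincaré's linearization theorem, $V$ and $C$ are analytic functions of $e^{-\lambda x}$ for large $x$. Moreover $C'/C=-\lambda+O(e^{-\lambda x})$.

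We can therefore fix $\varrho_0\in(0,1)$ so that the following hold on $\Sigma=\{x\in\mathbb C:\operatorname{dist}(x,[0,\infty))\le\varrho_0\}$.

* The functions $\bar\Psi$, $\bar\Psi'$, $\bar\Psi''$, $\bar{\mathsf c}^{\pm1}$, $W^{\pm1}$ and $(W+C)^{-1}$ are holomorphic and bounded.
* The only zero of $W-C$ is $x_s$.

Let $\mathcal O$ be the algebra of functions holomorphic on $\Sigma$ that are $O(e^{-c\operatorname{Re}x})$ for some $c>0$.

We now write $\sigma$ for the spectral parameter and use the variables $\varphi=(v/C,-q,s,\sqrt L\,h/C)$. When $L=0$ the fourth component is omitted. The problem with sources is
$$\sigma\varphi+A\varphi'+(\sqrt L\,J+H)\varphi=F,\qquad \varphi(0)-\eta\,\mathbf b=G, \tag{5.1}$$
where
$$A=\begin{pmatrix}W&C&0&0\\C&W&0&0\\0&0&W&0\\0&0&0&W\end{pmatrix},\qquad J=\begin{pmatrix}0&0&0&0\\0&0&0&-C\\0&0&0&0\\0&C&0&0\end{pmatrix}.$$
The matrix $H$ has entries in $\mathcal O$ and is independent of $\sigma$ and $L$. The vector $\mathbf b$ is $\mathcal S_\sigma(0)$ in the new variables:
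$$\mathbf b=\Big(\frac{\sigma|V_1|}{C_1},\,-\frac{2\sigma}\gamma,\,-\frac{2\sigma}\gamma,\,\frac{\sqrt L\,|V_1|}{C_1}\Big)+\text{a constant vector}.$$

**Lemma 5.1.** *Let $F\in\mathcal O^4$ and $G\in\mathbb C^4$. For $\operatorname{Re}\sigma>0$ with $E(\sigma,L)\ne0$, problem (5.1) has a solution $(\varphi,\eta)\in\mathcal O^4\times\mathbb C$. The product $E\cdot(\varphi,\eta)$ is holomorphic in $\operatorname{Re}\sigma>0$, with locally uniform exponential decay in $x$. If $\operatorname{Re}\sigma>0$ and $E(\sigma,L)=0$, the homogeneous problem has a solution with $\varphi\in\mathcal O^4$ and $\eta=1$.*

*Proof.* Use the variables $\Phi$, and write $f$ and $G$ for the data in those variables. By (3.1), $\hat f=c_f\,\mathbf e/\xi+{}$(holomorphic) for a scalar $c_f$. The Frobenius recursion starting from $\Phi(x_s)=-c_f\mathbf e/\alpha$ gives a particular solution $\Phi^{\rm p}$, holomorphic in $x$ and $\sigma$. It continues to $\Sigma$.

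Add the homogeneous solution with initial value $G+\eta\mathcal S_\sigma(0)-\Phi^{\rm p}(0)$. This solution is holomorphic at $x_s$ exactly when
$$\eta E=\psi(0)\big(\Phi^{\rm p}(0)-G\big).$$
Finally, for large $\operatorname{Re}x$ the equation is $\varphi'=(-\sigma+o(1))\varphi+A^{-1}F$. Gronwall's inequality on horizontal lines gives the decay. $\square$

Fix $\Lambda\ge2$. For an integer $n\ge1$, call $(\sigma,L)$ *$n$-admissible* if
$$\operatorname{Re}\sigma\ge n/\Lambda,\qquad |\sigma|+\sqrt L\le\Lambda n .$$
Write $\|\cdot\|$ for the $L^2(0,\infty)$ norm and $\varphi^{(j)}=\partial_x^j\varphi$.

**Lemma 5.2.** *There are $n_0\ge2$ and $K$, depending only on $\Lambda,\gamma,d$, with the following property. Let $n\ge n_0$, let $(\sigma,L)$ be $n$-admissible, and let $(\varphi,\eta)\in\mathcal O^4\times\mathbb C$ solve (5.1). Then*
$$n\|\varphi\|+n^{3/2}|\eta|\le K\big(\|F\|+n^{1/2}|G|\big). \tag{5.2}$$
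*For $j\ge1$,*
$$(n+j)\|\varphi^{(j)}\|\le KR_j+K(n+j)\Big((n+j-1)\|\varphi^{(j-1)}\|+R_{j-1}\Big), \tag{5.3}$$
*where*
$$R_j=\|F^{(j)}\|+\sum_{i=1}^j\frac{j!}{(j-i)!}\,\varrho_0^{-i}(n+j-i)\|\varphi^{(j-i)}\| .$$

*Proof of (5.2).* On the real axis, $A$ is symmetric and $J$ is antisymmetric. Pairing (5.1) with $\varphi$ gives, for large $n$,
$$n\|\varphi\|\le K\big(n^{1/2}|\varphi(0)|+\|F\|\big)\le K\big(n^{3/2}|\eta|+n^{1/2}|G|+\|F\|\big). \tag{5.4}$$

To bound $\eta$, set
$$\Gamma=\sqrt{\sigma^2+W_1L},\qquad \beta=\sigma+C_1\Gamma/W_1,\qquad \Omega=\sigma+\beta W_1,\qquad \mathbf l=(\beta C_1,\,-\Omega,\,0,\,-C_1\sqrt L).$$
We take the principal square root, so $\operatorname{Re}\Gamma\ge\operatorname{Re}\sigma$ and $\operatorname{Re}\beta\ge n/\Lambda$. Since $C_1^2-W_1^2=W_1$, we have $C_1^2\beta^2=\Omega^2+C_1^2L$. It follows that
$$\mathbf l\big(\sigma+\beta A(0)+\sqrt L\,J(0)\big)=0,\qquad \mathbf lA(0)=C_1(-\sigma,\,\Gamma,\,0,\,-W_1\sqrt L).$$
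Therefore
$$\mathbf lA(0)\mathbf b=-\Gamma\Big(|V_1|\Gamma+\frac{2C_1}\gamma\sigma\Big)+O(n). \tag{5.5}$$
The leading term vanishes at the glancing frequencies $\Gamma=0$. For admissible pairs, however, its modulus is at least $|V_1|n^2/\Lambda^2$.

Multiply (5.1) by $e^{-\beta x}\mathbf l$ and integrate by parts. Since $A$ and $J$ are Lipschitz,
$$|\mathbf lA(0)\varphi(0)|\le Kn\int_0^\infty e^{-nx/\Lambda}\big((1+nx)|\varphi|+|F|\big)dx\le Kn^{1/2}\big(\|\varphi\|+\|F\|\big).$$
With (5.5), this gives $n^{3/2}|\eta|\le K(\|\varphi\|+\|F\|+n^{1/2}|G|)$. Insert this in (5.4) and absorb $\|\varphi\|$.

*Proof of (5.3).* Differentiate (5.1) $j$ times:
$$(\sigma+jA'+\sqrt L\,J+H)\varphi^{(j)}+A\varphi^{(j+1)}=\mathcal R_j,$$
$$\mathcal R_j=F^{(j)}-\sum_{i=1}^j\Big[\binom ji(\sqrt L\,J+H)^{(i)}+\binom j{i+1}A^{(i+1)}\Big]\varphi^{(j-i)} .$$
Cauchy's estimates give $\|\mathcal R_j\|\le KR_j$. Hence, for $j\ge0$,
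$$\|A\varphi^{(j+1)}\|\le K\big((n+j)\|\varphi^{(j)}\|+R_j\big). \tag{5.6}$$

The matrix $A$ has constant eigenvectors, with eigenvalues $W\pm C$, $W$, $W$. Only $W-C$ vanishes, and only at $x_s$, where its derivative is $\kappa>0$. Also $A$ tends to the identity at infinity. Thus
$$A'\ge c-KA^2\qquad\text{on }[0,\infty).$$
For $j\ge1$, pairing the differentiated equation with $\varphi^{(j)}$ therefore gives
$$c(n+j)\|\varphi^{(j)}\|^2\le Kj\|A\varphi^{(j)}\|^2+K|\varphi^{(j)}(0)|^2+KR_j\|\varphi^{(j)}\| .$$
Since $A(0)$ is invertible, (5.6) yields
$$|\varphi^{(j)}(0)|^2\le K\|A\varphi^{(j)}\|\,\|(A\varphi^{(j)})'\|\le K\|A\varphi^{(j)}\|\big((n+j)\|\varphi^{(j)}\|+R_j\big).$$
Using $\|A\varphi^{(j)}\|\le K\|\varphi^{(j)}\|$, we obtain
$$(n+j)\|\varphi^{(j)}\|\le K(n+j)\|A\varphi^{(j)}\|+KR_j .$$
Now apply (5.6) with $j-1$ in place of $j$. $\square$

By Lemma 5.1 and (5.2), $E(\sigma,L)\ne0$ for $n$-admissible pairs with $n\ge n_0$. In particular, $E(\cdot,L)$ never vanishes identically, and the solution in Lemma 5.1 is meromorphic in $\sigma$.

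## 6. Proof of Theorems 3 and 1

We expand the solution in the unstable exponentials. This follows the idea of the parameterization method [5] and of the analytic instability arguments of Grenier–Nguyen [13] and Bian [2].

### Step 1. Fixing the boundary

Put $\zeta=e^{-x}\eta$. For $x\ge0$, define Alinhac's good unknown $\phi$ [1] by
$$\Psi(\tau,x+\zeta,\theta)=\bar\Psi(x)+\zeta\bar\Psi'(x)+\phi(\tau,x,\theta).$$
In (1.1), the factor $e^{-\lambda x}$ becomes $e^{-\lambda(x+\zeta)}$. The derivatives $\partial_x,\partial_\tau,\partial_\theta$ become
$$\frac{\partial_x}{1-\zeta},\qquad \partial_\tau-\frac{\zeta_\tau\partial_x}{1-\zeta},\qquad \partial_\theta-\frac{\zeta_\theta\partial_x}{1-\zeta}.$$
The terms linear in $\zeta$ cancel, because $\bar\Psi(x+\zeta)$ solves the transformed equation for every small $\zeta$. So (1.1)–(1.2) become
$$(\partial_\tau+\mathscr L)\phi=\mathcal N(x;\mathbf z),\qquad \phi|_{x=0}-\mathscr B\eta=\mathcal N_b(\eta,\eta_\tau,\eta_\theta), \tag{6.1}$$
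where
$$\mathbf z=(\phi,\ \partial_x\phi,\ \partial_\theta\phi,\ \operatorname{div}\phi_{\mathsf w},\ \zeta,\ \zeta_\tau,\ \zeta_\theta).$$
The left sides are the linearized operators. On the harmonic of degree $l$, with $L=l(l+d-2)$, they reduce to (5.1) under the substitution
$$\phi=e^{\sigma\tau}\big(\bar{\mathsf c}\,\varphi_1Y_l,\ \varphi_2Y_l,\ \varphi_3Y_l,\ \bar{\mathsf c}\,\varphi_4\,\partial_\theta Y_l/\sqrt L\big).$$
The functions $\mathcal N$ and $\mathcal N_b$ are bounded and holomorphic for $x\in\Sigma$ and for their other arguments in a fixed polydisc. They vanish to second order at the centre of the polydisc, and they respect parity in $\theta$.

### Step 2. The formal series

Call a function *of order $n$* if it is a finite sum of terms $\tau^ie^{\sigma\tau}f_{i,\sigma}$, where

* $\sigma=j\mu+(n-j)\bar\mu$ for some $0\le j\le n$, and
* $f_{i,\sigma}$ is a trigonometric polynomial in $\theta$ of degree at most $n\ell$, with coefficients in $\mathcal O$ (in $\mathbb C$ for boundary functions).

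Orders add under multiplication. The even trigonometric polynomials of degree at most $n\ell$ are spanned by the $Y_l$ with $l\le n\ell$. The odd ones are spanned by the corresponding $\partial_\theta Y_l$. We can therefore choose $\Lambda$, depending on $\mu$ and $\ell$, so that **every pair $(\sigma,L)$ occurring at order $n$ is $n$-admissible.**

We seek $(\phi,\eta)=\sum_{n\ge1}(\phi_n,\eta_n)$, with the $n$-th term of order $n$. The first term is the real part of the eigenmode. For $n\ge2$ we must solve
$$(\partial_\tau+\mathscr L)\phi_n=F_n,\qquad \phi_n|_{x=0}-\mathscr B\eta_n=G_n. \tag{6.2}$$
Here $F_n$ and $G_n$ are the order-$n$ parts of $\mathcal N$ and $\mathcal N_b$. They depend only on earlier terms.

It suffices to treat one harmonic and a source $\tau^ie^{\sigma_0\tau}(F,G)$. Let $(\varphi,\eta)(\sigma)$ be the meromorphic solution from Lemma 5.1. Then
$$\operatorname*{Res}_{\sigma=\sigma_0}\ \frac{i!\,e^{\sigma\tau}}{(\sigma-\sigma_0)^{i+1}}\,(\varphi,\eta)(\sigma)$$
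is a solution. It is $e^{\sigma_0\tau}$ times a polynomial in $\tau$, of degree at most $i$ plus the order of the pole at $\sigma_0$. Summing and taking real parts solves (6.2). No non-resonance assumption is needed.

There are no poles when $n\ge n_0$. Choose $\mathsf P\ge1$ so that $(\phi_n,\eta_n)$ has degree at most $\mathsf Pn$ in $\tau$ for $n<n_0$. By induction, this bound holds for all $n$.

### Step 3. Norms

From now on, $\|\cdot\|$ is the $L^2$ norm on $(0,\infty)\times(0,\pi)$ for the measure $\sin^{m-1}\theta\,dx\,d\theta$. For boundary functions, $|\cdot|$ is the corresponding norm on $(0,\pi)$.

Let $0<\varrho\le\varrho_0/2$. For time-independent $f(x,\theta)$ and $G(\theta)$ of angular degree at most $n\ell$, put
$$w_{n,j}=\frac{\varrho^j\,n!}{(n+j)!},\qquad \|f\|_{n,b}=\sum_{j\ge0}(n+j)^bw_{n,j}\|\partial_x^jf\|,\qquad |G|_{n,b}=n^b|G| .$$
These norms are finite when $f$ has coefficients in $\mathcal O$, since $w_{n,j}\le\varrho^j/j!$. The following bounds have constants independent of $n$, $n_1$ and $n_2$.

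*Derivatives.* We have
$$\|\partial_xf\|_{n,2}+\|\partial_\theta f\|_{n,2}\le K\|f\|_{n,3}$$
for even or odd $f$, and the same bound for $\operatorname{div}f$ when $f$ is odd. The $x$-derivative is handled by $\varrho w_{n,j}=(n+j+1)w_{n,j+1}$. Expansion in harmonics shows that $\partial_\theta$ on even functions, and $\operatorname{div}$ on odd functions, cost a factor $Kn$. For odd $f$, integration by parts gives $\|\partial_\theta f\|\le\|\operatorname{div}f\|$.

*Supremum bound.* By Bernstein's inequality, an even or odd trigonometric polynomial of degree at most $n\ell$ has at least half its maximum modulus on a subinterval of $[0,\pi]$ of length $1/(2n\ell)$. So its supremum is at most $Kn$ times its weighted $L^2$ norm. Together with Sobolev's inequality in $x$, this gives
$$\sum_jw_{n,j}\|\partial_x^jf\|_{L^\infty}\le K\|f\|_{n,2}. \tag{6.3}$$

*Products.* Let $n=n_1+n_2$ and $j=j_1+j_2$. The inequality $\binom j{j_1}\binom n{n_1}\le\binom{n+j}{n_1+j_1}$ says that
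$$\binom j{j_1}w_{n,j}\le w_{n_1,j_1}w_{n_2,j_2}.$$
Also $(n+j)^2\le2(n_1+j_1)^2+2(n_2+j_2)^2$. Leibniz's rule and the supremum bounds give
$$\|f\tilde f\|_{n,2}\le K\|f\|_{n_1,2}\|\tilde f\|_{n_2,2},\qquad |G\tilde G|_{n,5/2}\le K|G|_{n_1,5/2}|\tilde G|_{n_2,5/2}. \tag{6.4}$$
The same weight inequality with $n_1=0$, and Cauchy's estimates, control multiplication by a bounded holomorphic function on $\Sigma$. Its operator norm for $\|\cdot\|_{n,b}$, $b=2,3$, is at most $K$ times its supremum. Finally, $\|e^{-x}G\|_{n,2}\le K|G|_{n,2}$.

### Step 4. The linear estimate loses no derivatives

Fix $n\ge n_0$ and an exponent $\sigma$ of order $n$. The constants in Lemma 5.2 do not depend on the harmonic. By orthogonality and Minkowski's inequality, (5.2) and (5.3) therefore hold for sums of harmonics of degree at most $n\ell$.

Put $X_j=(n+j)^3w_{n,j}\|\varphi^{(j)}\|$ and $\tilde R_j=(n+j)^2w_{n,j}R_j$. We have
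$$(n+j)w_{n,j}=\varrho w_{n,j-1},\qquad \frac{j!}{(j-i)!}w_{n,j}\le\varrho^iw_{n,j-i}.$$
Hence, with $K$ independent of $\varrho$,
$$X_j\le K\tilde R_j+K\varrho\,(X_{j-1}+\tilde R_{j-1})\qquad(j\ge1),$$
$$\tilde R_j\le(n+j)^2w_{n,j}\|F^{(j)}\|+\sum_{i=1}^j(1+i)^2(\varrho/\varrho_0)^iX_{j-i}.$$
Summing gives $\sum X_j\le X_0+K\|F\|_{n,2}+K\varrho\sum X_j$. The sum is finite. Fix $\varrho$ small enough to absorb the last term, and bound $X_0$ and $\eta$ by (5.2). This proves
$$\|\varphi\|_{n,3}+|\eta|_{n,7/2}\le K\big(\|F\|_{n,2}+|G|_{n,5/2}\big). \tag{6.5}$$
The same estimate holds in the variables $\phi$, since $\bar{\mathsf c}^{\pm1}$ are bounded and holomorphic on $\Sigma$.

Extend each norm to functions of order $n$ by
$$\Big\|\sum\tau^ie^{\sigma\tau}f_{i,\sigma}\Big\|_{n,b}=\sum T^i\|f_{i,\sigma}\|_{n,b},\qquad T\ge1,$$
and put $U_n=\|\phi_n\|_{n,3}+|\eta_n|_{n,7/2}$.

Apply (6.5) to each coefficient in (6.2). Treat as sources the terms in which $\partial_\tau$ falls on a power $\tau^i$. Since $i\le\mathsf Pn$, they contribute at most $K\mathsf PT^{-1}U_n$. Fix $T$ large enough to absorb them. Then
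$$U_n\le K\big(\|F_n\|_{n,2}+|G_n|_{n,5/2}\big),\qquad n\ge n_0. \tag{6.6}$$

### Step 5. Convergence

By Step 3, the order-$n$ part of each entry of $\mathbf z$ has $\|\cdot\|_{n,2}$-norm at most $KU_n$. The order-$n$ parts of $\eta,\eta_\tau,\eta_\theta$ have $|\cdot|_{n,5/2}$-norm at most $KU_n$.

Expand $\mathcal N$ and $\mathcal N_b$ in Taylor series. Cauchy's estimates, (6.4) and (6.6) give a constant $K_*$ such that
$$U_n\le\sum_{i\ge2}K_*^{\,i}\sum_{n_1+\dots+n_i=n}U_{n_1}\cdots U_{n_i},\qquad n\ge n_0 .$$
By the implicit function theorem, the equation
$$\mathcal U(z)=\sum_{1\le n<n_0}U_nz^n+\frac{K_*^2\,\mathcal U(z)^2}{1-K_*\mathcal U(z)},\qquad \mathcal U(0)=0,$$
has a holomorphic solution near $z=0$. By induction, its Taylor coefficients dominate the $U_n$. Thus $U_n\le B^n$ for some $B$.

Now use (6.3) and $w_{n,j}^{-1}\le\varrho^{-j}j!\,2^{n+j}$. Each $\phi_n$ extends holomorphically to the set
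$$\operatorname{dist}(x,[0,\infty))<\varrho/4,\qquad |\operatorname{Im}\theta|<1,\qquad |\operatorname{Im}\tau|<1 .$$
On this set, $\phi_n$ and $\eta_n$ are bounded pointwise by
$$\big(B_1(1+|\tau|)^{\mathsf P}e^{\operatorname{Re}\mu\,\operatorname{Re}\tau}\big)^n$$
for some $B_1$.

The series therefore converges absolutely and uniformly when $\operatorname{Re}\tau$ is sufficiently negative. The terms with $n\ge2$ sum to $O(e^{\frac32\operatorname{Re}\mu\operatorname{Re}\tau})$. Cauchy's estimates give the same bounds for all derivatives on the real domain.

For such $\tau$, the arguments of $\mathcal N$ and $\mathcal N_b$ are small and their series may be rearranged. So the sum solves (6.1), with $|\zeta|<1$ and $D>0$. The parities in $\theta$ make the flow analytic across the axis. This proves Theorem 3. $\square$

### Proof of Theorem 1

Apply Theorem 3 to the eigenvalue $\mu\in(0,1)$ of Theorem 2(a). The pressure immediately behind the shock is
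$$p=\frac2{\gamma+1}\,e^{2\varepsilon\tau}\,\frac{e^{2\eta}(1-\eta_\tau)^2}{1+\eta_\theta^2}.$$
Since $\eta=e^{\mu\tau}\cos\theta+O(e^{3\mu\tau/2})$, together with its derivatives,
$$\log\frac{\max_\theta p}{\min_\theta p}=4(1-\mu)e^{\mu\tau}+O(e^{3\mu\tau/2}).$$
Because $\mu<1$, we may decrease $\tau_*$ so that the pressure ratio at $\tau_*$ equals $1+c_0$ for some $c_0>0$.

The system (1.1)–(1.2) is autonomous in $\tau$. Given $\tau_1>0$, consider the solution $(\Psi,\eta)(\tau+\tau_*-\tau_1)$ on $0\le\tau\le\tau_1$. It satisfies $\operatorname{dist}_j(0)\le K_je^{-\mu\tau_1}$, and its pressure ratio at $\tau_1$ is $1+c_0$. $\square$
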